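\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\xparagraph}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Logarithmic Depth Suffices for Individualization-Refinement\\ on Strongly Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strongly regular graphs are the traditional hard inputs for individualization-refinement (IR) algorithms. We prove that a strongly regular graph of order $n$ has $O(\log n)$ vertices whose individualization, followed by color refinement, produces a discrete coloring. The only exceptions are unions of cliques, line graphs of complete and of complete bipartite graphs, and their complements. The bound is optimal, while all earlier general bounds were powers of $n$.

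Consequently, an IR-algorithm with a suitable cell selector canonically labels these graphs in time $n^{O(\log n)}$. As a tool we prove a new restriction on the parameters of strongly regular graphs.
\end{abstract}

\section{Introduction}
Practical graph isomorphism solvers are built on individualization and refinement~\cite{MP}. They apply color refinement, branch over the vertices of a color class, and repeat until every vertex has its own color. Their running time is governed by the part of the resulting IR-tree that they visit. Anders and Schweitzer~\cite{AS} determined near optimal ways to traverse such trees. Anders, Brachter and Schweitzer~\cite{ABS} characterized the trees that occur. Since running time is measured in the size of the input, they closed by asking how the order of a graph relates to the tree it produces.

For arbitrary graphs the relation can be as bad as exponential. Neuen and Schweitzer~\cite{NS} constructed graphs on which a linear number of vertices must be individualized, whatever the cell selector. These graphs are asymmetric, so the obstacle lies entirely in what refinement fails to see. They were designed for this purpose. The classical natural source of hard instances is the class of strongly regular graphs, and for this class it has been open whether a similar obstacle exists.

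\xparagraph{Contribution.}
We show that it does not. Let $\dep(G)$ be the least number of vertices of $G$ whose individualization makes color refinement produce a discrete coloring. Call a strongly regular graph \emph{exceptional} if it or its complement is a disjoint union of cliques, or the line graph of a complete or a complete bipartite graph. These graphs are easy to recognize and have $\dep(G)=\Omega(\sqrt n)$.

\begin{theorem}\label{thm:main}
Every non-exceptional strongly regular graph $G$ of order $n$ has $\dep(G)=O(\log n)$.
\end{theorem}

The bound is optimal. In the Latin square graph of $\mathbb F_2^d$, which has order $4^d$, any set of fewer than $d/2$ vertices is fixed pointwise by a non-trivial linear automorphism.

Babai~\cite{Babai80} proved $\dep(G)=O(\sqrt n\log n)$ in 1980. Spielman~\cite{Spielman} brought the analysis of IR on strongly regular graphs down to the exponent $1/3$, and Chen, Sun and Teng reached the exponent $9/37$ (see~\cite[Section~1.4]{SW}). A combination of IR with group theory gives time $\exp(\widetilde O(n^{1/5}))$~\cite{BCSTW}. Logarithmic bounds were known for graphs of linear degree~\cite{Babai80}, for Latin squares~\cite{Miller} and for Steiner $2$-designs~\cite{BW,CST}. In the last two cases the algorithms work on the geometry, whereas we refine the graph itself. Babai has conjectured more generally that few individualizations split a primitive coherent configuration, apart from explicit exceptions (see~\cite[Section~1.5]{SW}). Theorem~\ref{thm:main} settles this for strongly regular graphs. It also bounds their Weisfeiler-Leman dimension by $O(\log n)$.

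Isomorphism of general graphs can be tested in quasipolynomial time by other methods~\cite{Babai16}, and a bound of $n^{O(\log n)}$ was recently announced~\cite{HJ}. By~\cite{NS}, such results do not carry over to IR-algorithms.

\xparagraph{Cell Selectors.}
Theorem~\ref{thm:main} yields one cell selector under which the IR-tree of every non-exceptional strongly regular graph has a leaf on level $O(\log n)$. A breadth-first traversal then finds a canonical labeling in time $n^{O(\log n)}$ (Lemma~\ref{lem:selector}). We make no claim about the length of the other branches, or about the selectors of particular solvers.

\xparagraph{Techniques.}
Color refinement counts homomorphisms from trees whose leaves are mapped to individualized vertices. If each leaf may choose among a few random vertices, then $s$ individualizations define $2^{\Omega(s)}$ vertex sets. We want these sets to be small and to cover much of the graph. Two difficulties arise.
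\begin{enumerate}
\item Taking neighborhoods and intersections changes sizes in large jumps. A set may jump from too small to be hit to so large that it distinguishes nothing.
\item Adjacent vertices may have far more common neighbors than non-adjacent ones. Then the sets cluster and fail to expand.
\end{enumerate}
For the first issue we introduce \emph{probes}, random families of sets with controlled second moments, and show that a small advantage can be amplified at a cost linear in its logarithm. For the second we need the following restriction on the parameters, which are defined in Section~\ref{sec:param}.

\begin{theorem}\label{thm:param}
There is a constant $C$ such that every primitive strongly regular graph with integral smallest eigenvalue $-m$ and $\lambda\le 3m\mu$ satisfies $\lambda\le C\max\{\mu,m^3\}$.
\end{theorem}

The hypothesis $\lambda\le3m\mu$ can fail only for Steiner and Latin square graphs~\cite{KLMP}. For all other graphs we obtain $\lambda=O(m^4)$, where Neumaier's bounds~\cite{Neumaier} give $O(m^6)$ and~\cite{KLMP} gives $O(m^5)$.

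\section{Individualization-Refinement Trees}\label{sec:ir}
We use the terminology of~\cite{MP,ABS}. A graph $G$ has vertex set $V$, order $n$, adjacency matrix $A$ and neighborhoods $N(v)$. The all-ones matrix is $J$, the entrywise product of matrices is $\circ$, and logarithms are binary.

\xparagraph{Color Refinement and Individualization.}
A partition of $V$ into \emph{cells} is \emph{equitable} if any two vertices of the same cell have equally many neighbors in each cell. Individualizing a set $S$ and applying color refinement produces the coarsest equitable partition in which the vertices of $S$ are singletons. We write $u\equiv_S v$ if $u$ and $v$ share a cell of this partition. A function on $V$ is \emph{$S$-definable} if it is constant on the cells, and a set is $S$-definable if its indicator function is. We omit $S$ when it consists of all vertices individualized so far.

\begin{fact}\label{fact:def}
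Definable functions are closed under pointwise operations and under multiplication by $A$. They stay definable when $S$ grows. If $u\equiv v$, then every neighbor of $u$ shares its cell with a neighbor of $v$.
\end{fact}

\xparagraph{IR-Tree.}
Color refinement orders the cells in an isomorphism invariant way. A \emph{cell selector} invariantly picks a non-singleton cell. The nodes of the IR-tree are sequences of vertices, the root is the empty sequence, and the children of a node extend it by one vertex of the selected cell. A node is a leaf if its partition is \emph{discrete}, that is, if it consists of singletons.

\begin{lemma}\label{lem:selector}
There is a cell selector under which the IR-tree of every graph $G$ has a leaf on level $\dep(G)$. It yields a canonical labeling in time $n^{O(\dep(G)+1)}$.
\end{lemma}
\begin{proof}
Find by exhaustive search all smallest sets whose individualization makes the current partition discrete. They have at most $\dep(G)$ vertices and meet no singleton cell. Select the first cell that meets one of them. Then some child needs one vertex fewer. Traverse the tree level by level until a level contains leaves. Each of these leaves orders $V$, and the lexicographically least of the resulting adjacency matrices is canonical.
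\end{proof}

\section{Necessary Conditions on the Parameters}\label{sec:param}
A graph is \emph{strongly regular} with parameters $(n,k,\lambda,\mu)$ if it is $k$-regular, adjacent vertices have $\lambda$ common neighbors, and distinct non-adjacent vertices have $\mu$. It is \emph{primitive} if it and its complement are connected. Non-exceptional graphs are primitive. The eigenvalues other than $k$ are $r>0$ and $-m<0$, where
\[
rm=k-\mu,\qquad r-m=\lambda-\mu,\qquad \mu(n-k-1)=k(k-\lambda-1).
\]
Unless $k=(n-1)/2$, both are integers and $m\ge2$~\cite{BvM}. We use two published results on primitive graphs with integral eigenvalues.

\begin{fact}[Neumaier~\cite{Neumaier}]\label{fact:mu}
We have $\mu\le m^3(2m-3)$.
\end{fact}
\begin{fact}[Koolen, Lv, Markowsky and Park~{\cite[Theorem~1.3]{KLMP}}]\label{fact:lines}
If $\lambda>3m\mu$, then $G$ is a Steiner graph with $\mu=m^2$ or a Latin square graph with $\mu=m(m-1)$.
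\end{fact}
If $\lambda>3m\mu$ we say that $G$ has \emph{long lines}. We describe these graphs in Section~\ref{sec:lines}.

Complementation preserves equitable partitions, so for Theorem~\ref{thm:main} we may assume $k\le(n-1)/2$. Then $\mu\le 2k^2/n$. The row sums of $A^2$ give $\min\{\lambda,\mu\}\le k^2/n$. Put
\[
\nu=\max\{\lambda,\mu\},\qquad q=\frac nk,\qquad \ell=\frac k\nu,\qquad \alpha=\frac q\ell=\frac{\nu n}{k^2},\qquad D=\frac{\log n}{\log\ell}.
\]

\begin{lemma}[Babai~\cite{Babai80}]\label{lem:dense}
If $G$ is primitive and $k\le (n-1)/2$, then $\ell\ge4/3$ and $\dep(G)=O(q\log n)$.
\end{lemma}
\begin{proof}
Two neighborhoods differ in $2(k-\lambda)$ or in $2(k-\mu)$ vertices. The larger number is at least $k$. Since $G$ and its complement have diameter two, it is at most twice the smaller one. So $\nu\le3k/4$, and a random vertex separates a given pair with probability at least $1/(2q)$.
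\end{proof}

We now prove Theorem~\ref{thm:param}. The first step is an asymptotic variant of the lower bound on the number of $4$-cliques due to Bondarenko, Prymak and Radchenko~\cite{BPR}.

\begin{proof}[Proof of Theorem~\ref{thm:param}]
Suppose there is a sequence of graphs with $\lambda\le3m\mu$, $\lambda/\mu\to\infty$ and $\lambda/m^3\to\infty$. Then $m\to\infty$ and $\mu/m^2\to\infty$. Moreover $r\sim\lambda$, $k\sim m\lambda$, $k^2/n\sim\mu$ and $q\to\infty$. We derive the contradiction $\mu=O(m^2)$.

\emph{Counting $4$-cliques.} Let $\gamma=(k+m)/n$ and $B=A+mI-\gamma J$. This is $r+m$ times the projection onto the $r$-eigenspace, so it is the Gram matrix of vectors $z_v$. As $B\circ B$ is a linear combination of $I$, $A$ and $J$, we have $(B\circ B)B=\beta B$ for a scalar $\beta$. The entries of $B$ give $\tr B\sim nm$ and $\sum B_{uv}^3\sim\sum B_{uv}^4\sim nk$. Hence $\beta\sim\lambda$. Consider the tensors
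\[
X=\sum_v z_v^{\otimes4},\qquad Y=\sum_{u,v}B_{uv}\,z_u\otimes z_u\otimes z_v\otimes z_v .
\]
They satisfy
\[
X\cdot X\sim nk,\qquad X\cdot Y=\beta^2\tr B\sim nk\lambda,\qquad Y\cdot Y=\beta^2(r+m)\tr B\sim nk\lambda^2 .
\]
Let $Y'$ and $Y''$ be defined like $Y$ with the two other pairings of the four positions. Any two of $Y,Y',Y''$ have inner product $\Theta=\sum_{v_1,\dots,v_4}\prod_{i<j}B_{v_iv_j}$. The Cauchy-Schwarz inequality for $X$ and $Y+Y'+Y''$ reads $3(X\cdot Y)^2\le(X\cdot X)(Y\cdot Y+2\Theta)$. Thus $\Theta\ge(1-o(1))nk\lambda^2$.

Write $B=A'-\gamma J$ with $A'=A+mI$, and expand $\Theta$ according to the set of edges of $K_4$ on which $A'$ is chosen. Sets of odd size contribute non-positive terms. A set of size zero or two contributes $\gamma^6n^4\sim nk\mu^2/q$. A triangle with a pendant edge contributes $\gamma^2(k+m)\tr A'^3=O(nk\lambda\mu/q)$. A $4$-cycle contributes $\gamma^2\tr A'^4=\gamma^6n^4+O(nk\lambda^2/q^2)$. The full set contributes the number of ordered $4$-cliques, plus $O(nk\lambda m+nkm^3+nm^6)$ for tuples with repetitions. Hence there are at least $(1-o(1))nk\lambda^2$ ordered $4$-cliques.

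\emph{Large cliques.} It follows that for all but a fraction $o(1)$ of the edges, the $\lambda$ common neighbors of the endpoints induce a graph of density $1-o(1)$. In this graph at least $0.9\lambda$ vertices have degree at least $0.9\lambda$. They are pairwise adjacent because $0.8\lambda>\mu$. So almost every edge lies in a \emph{large} clique, meaning a maximal clique with at least $0.9\lambda$ vertices.

Two maximal cliques share at most $\mu$ vertices, and if they share an edge then their union has at most $\lambda+2$ vertices. So two large cliques share at most one vertex, and each vertex lies in at most $2m$ of them. There are $(1-o(1))nk^2$ walks $u,x,v$ in which both edges lie in large cliques and $u,v$ are distinct and non-adjacent. Each pair $(u,v)$ accounts for at most $4m^2$ of them. Hence $\mu\sim k^2/n=O(m^2)$.
\end{proof}

\xparagraph{Standing Assumptions.}
We prove Theorem~\ref{thm:main} by contradiction. Fix a sequence of non-exceptional strongly regular graphs with $k\le(n-1)/2$ and $\dep(G)/\log n\to\infty$. Asymptotic notation refers to this sequence. Statements are meant for all sufficiently late members, and we pass to subsequences freely. By Lemma~\ref{lem:dense} we have $q\to\infty$, so the eigenvalues are integers. We may assume that we are in one of three cases.
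\begin{description}
\item[Case I:] $D=O(1)$.
\item[Case II:] $D\to\infty$ and the graphs do not have long lines.
\item[Case III:] $D\to\infty$ and the graphs have long lines.
\end{description}

\begin{lemma}\label{lem:ranges}
If the graphs do not have long lines, then the following hold.
\begin{enumerate}
\item $\alpha=O(\ell)$, $\ell\to\infty$ and $\mu\sim k^2/n$.
\item If $\alpha\to\infty$, then $\nu=\lambda$ and $k=O(\ell^4)$.
\item In Case II we have $1/2\le\alpha\le1+n^{-1/5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\alpha\le2\nu/\mu$, which is at most $4$ if $\lambda\le2\mu$. Otherwise $k\ge rm\ge m\lambda/2$, so $m\le2\ell$ and $\alpha\le6m\le12\ell$. Since $\alpha\ell=q\to\infty$, Part~1 follows. If $\alpha\to\infty$, then $\lambda/\mu\to\infty$, and Theorem~\ref{thm:param} gives $\lambda=O(m^3)$. Thus $k=\mu+rm=O(m^4)=O(\ell^4)$.

In Case II, Parts~1 and~2 show that $\alpha$ is bounded and at least $1/2$. So $q=n^{o(1)}$ and $\mu=n^{1-o(1)}$. Fact~\ref{fact:mu}, applied to $G$ and its complement, gives $m,r\ge n^{1/4-o(1)}$. Hence $|\lambda-\mu|=|r-m|\le k/\min\{r,m\}\le n^{3/4+o(1)}$. Now use $\alpha\le\nu/\min\{\lambda,\mu\}$.
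\end{proof}

\section{Probe Constructions}\label{sec:probes}
We first define probes and show that in Cases I and II a weak probe, called a seed, is enough to reach a discrete partition. We then construct seeds. Graphs with long lines are treated last.

For functions on $V$ we use the normalized inner product $\ip f\varphi=\frac1n\sum_vf(v)\varphi(v)$, with $\|f\|^2=\ip ff$ and $\|f\|_1=\ip{|f|}1$. Let $P=A/k$. Since $A^2\le kI+\nu J$ entrywise,
\begin{equation}\label{eq:P}
\|P\varphi\|^2\le\alpha\|\varphi\|_1^2+\|\varphi\|^2/k\qquad\text{for }\varphi\ge0 .
\end{equation}
Random vertices are always uniform and independent. For random $x_1,\dots,x_j$ put $F_j=q^j\prod_i\one_{N(x_i)}$. Then $\E F_j(v)=1$, and
\begin{equation}\label{eq:F}
\E F_j(u)F_j(v)=q^j,\quad(\lambda n/k^2)^j,\quad(\mu n/k^2)^j
\end{equation}
for equal, adjacent and non-adjacent $u,v$, respectively. We often use the bound $\Pr[X>0]\ge(\E X)^2/\E X^2$ for a random variable $X\ge0$.

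\subsection{Probes}
A \emph{probe} consists of a random set $S\subseteq V$ and random $S$-definable functions $w_\sigma\ge0$, indexed by a fixed finite set of \emph{labels}. Each label has a fixed \emph{height} $y_\sigma>0$, and all non-zero values of $w_\sigma$ are at least $y_\sigma$. For a number $g\ge1$, the \emph{gain}, we require
\begin{align}
\E\sum\nolimits_\sigma w_\sigma(v)&\le1\quad\text{for all }v\in V,\tag{P1}\\
\E\Big(\sum\nolimits_\sigma\ip{w_\sigma}{\varphi_\sigma}\Big)^2&\le\|\varphi\|_1^2+\|\Phi\|^2/n,\tag{P2}\\
\E\sum\nolimits_\sigma\ip{w_\sigma}{\varphi_\sigma}^2&\le\|\varphi\|_1^2/g+\|\Phi\|^2/n.\tag{P3}
\end{align}
Here $(\varphi_\sigma)$ is any fixed family of non-negative functions, and $\varphi=\max_\sigma\varphi_\sigma$ and $\Phi=\max_\sigma\sqrt{y_\sigma}\,\varphi_\sigma$ pointwise. The \emph{cost} of the probe is the maximum of $|S|$, and its \emph{mass} is $\E\sum_\sigma\|w_\sigma\|_1$. Intuitively, (P2) says that the total weight is spread like independent random points, and (P3) says that it is divided among at least about $g$ definable sets.

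If all heights are equal, it suffices to check families with $\varphi_\sigma=\varphi$. Discarding labels preserves the conditions. Suppose (P2) and (P3) hold only up to a factor $K$ on the right. Then we obtain a probe by replacing all functions by zero with probability $1-1/K$. This \emph{thinning} divides the mass by $K$.

\xparagraph{Products and Spreading.}
The \emph{product} of independent probes has tuples of labels as its labels. The functions, heights and gains are multiplied, and the sets $S$ are united. By Jensen's inequality, a product of $j$ copies of a probe of mass $p$ has mass at least $p^j$.

\begin{lemma}\label{lem:product}
Consider a product of $j$ probes. It satisfies (P1). If in each factor all heights are at least the inverse of the gain, it satisfies (P3) up to a factor $3^j$. If all heights are at least $1$, it also satisfies (P2) up to a factor $3^j$.
\end{lemma}
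\begin{proof}
(P1) is clear. We show that a product of two families $(w_\sigma)$ and $(w'_\rho)$, with gains $g$ and $g'$, loses a factor $3$. The estimates are linear in any factor already lost by the first family, so induction applies. Given $(\varphi_{\sigma\rho})$, put $\varphi_\sigma=\max_\rho\varphi_{\sigma\rho}$.

For (P2), condition on the first family and apply (P2) for the second to the functions $\sum_\sigma w_\sigma\varphi_{\sigma\rho}$. This gives the bound
\[
\E\Big(\sum\nolimits_\sigma\ip{w_\sigma}{\varphi_\sigma}\Big)^2+\frac1n\E\Big\|\Phi\sum\nolimits_\sigma w_\sigma/\sqrt{y_\sigma}\Big\|^2 .
\]
The first term is at most $\|\varphi\|_1^2+\|\Phi\|^2/n$, because $y_\rho\ge1$. Applying (P2) to the functions $n\one_{\{v\}}/\sqrt{y_\sigma}$ shows $\E(\sum_\sigma w_\sigma(v)/\sqrt{y_\sigma})^2\le2$. So the second term is at most $2\|\Phi\|^2/n$.

For (P3), apply (P3) for the second family to $(w_\sigma\varphi_{\sigma\rho})_\rho$, for each $\sigma$. This gives the bound
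\[
\frac1{g'}\E\sum\nolimits_\sigma\ip{w_\sigma}{\varphi_\sigma}^2+\frac1n\E\sum\nolimits_\sigma\|\Phi w_\sigma\|^2/y_\sigma .
\]
The first term is at most $\|\varphi\|_1^2/(gg')+\|\Phi\|^2/n$, because $g'y_\rho\ge1$. The same test functions as before and $gy_\sigma\ge1$ show $\E\sum_\sigma w_\sigma(v)^2/y_\sigma\le2$.
\end{proof}

To \emph{spread} a probe, replace each $w_\sigma$ by $Pw_\sigma$ and each $y_\sigma$ by $y_\sigma/k$, and thin by a factor $2$.

\begin{lemma}\label{lem:spread}
Spreading a probe with gain $g$ and heights at most $kY$, where $Y\le\ell$, gives a probe with gain $\min\{g,\ell/Y\}$, the same cost and half the mass.
\end{lemma}
\begin{proof}
We have $\ip{Pw_\sigma}{\varphi_\sigma}=\ip{w_\sigma}{P\varphi_\sigma}$. Let $\Phi$ refer to the new heights, so that $\Phi\le\sqrt Y\varphi$. Then $P\varphi_\sigma\le P\varphi$ and $\sqrt{y_\sigma}P\varphi_\sigma\le\sqrt kP\Phi$. By~\eqref{eq:P}, $k\|P\Phi\|^2/n\le(Y/\ell)\|\varphi\|_1^2+\|\Phi\|^2/n$.
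\end{proof}

\xparagraph{Discretization.}
The next two lemmas show that a probe with heights at most $1$ and enough gain completes the task.

\begin{lemma}\label{lem:small}
In Cases I and II there is a constant $c>0$ with the following property. If for $K=\ell^c$ at least $n/K$ vertices lie in cells of size at most $K$, then $O(D)$ further individualizations make the partition discrete.
\end{lemma}
\begin{proof}
It suffices to obtain more than $2n/\ell$ singletons. Indeed, let $X$ be the set of singletons. A vertex outside $X$ shares its neighbors in $X$ with another vertex, so it has at most $\nu$ of them. The spectral bound on cuts gives at least $(k-r)|X||V\setminus X|/n$ edges leaving $X$. As $r\le k/2$, either $X=V$ or $|X|\le2n/\ell$.

Let $U_u$ be the set of neighbors of $u$ in cells of size at most $K$. At least $n/(2K)$ vertices $u$ have $|U_u|\ge k/(2K)$. Fix such a vertex, individualize a random $x$, and put $f=q|U_u\cap N(x)|/|U_u|$. In Case II we have $\E f=1$ and $\E f^2\le\alpha+q/|U_u|\le1+n^{-1/6}$. In Case I we reset $f$ to $0$ if $x$ is equal or adjacent to $u$. Then $1\ge\E f\ge1-(\lambda+1)/k=1-o(1)$ and $f\le q\mu/|U_u|\le4K$.

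Let $v\ne u$ and suppose $u\equiv v$ after individualizing $x$. By Fact~\ref{fact:def}, each $u'\in U_u\cap N(x)$ is adjacent to $v$, or another vertex of its old cell is adjacent to $x$. For $c<1/2$ this gives
\[
\E\big[f\one[u\equiv v]\big]\le\nu/|U_u|+K\nu/k\le3K/\ell\le\ell^{-1/2}.
\]
Now individualize $t=\lceil3D\rceil$ random vertices and multiply the $t$ copies of $f$. The product has mean $1-o(1)$. Outcomes in which $u$ is not a singleton contribute at most $n\ell^{-t/2}=o(1)$. The second moment is at most $(4K)^t$ in Case I and at most $2$ in Case II. So the expected number of singletons is at least $n/(4K)^{t+1}$ or $n/(8K)$, respectively. For small $c$ this exceeds $2n/\ell$.
\end{proof}

\begin{lemma}\label{lem:finish}
In Cases I and II there is a constant $c'>0$ with the following property. Suppose a probe has cost $s$, gain $g$, mass $p$ and heights in $[z/g,1]$, where $2\le z\le n$ and $\log(2/p)\le c'(\log z)/D$. Then $\dep(G)=O(s\log n/\log z+D)$.
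\end{lemma}
\begin{proof}
Let $(w_\sigma)$ be the product of $t=\lceil\log n/\log z\rceil$ copies, and let $w=\sum_\sigma w_\sigma$. The support $U_\sigma$ of $w_\sigma$ has at most $n\|w_\sigma\|_1/y_\sigma$ elements. Applying Lemma~\ref{lem:product} and (P3) to the constant functions $1/\sqrt{y_\sigma}$ gives
\[
\E\sum\nolimits_\sigma\|w_\sigma\|_1|U_\sigma|\le3^t(nz^{-t}+1)\le2\cdot3^t .
\]
Put $K=4(3/p^2)^t$, and let $U$ be the union of all $U_\sigma$ with $|U_\sigma|\le K$. It consists of cells of size at most $K$. The mass is at least $p^t$ and the larger supports contribute at most $p^t/2$. Hence $\E\ip w{\one_U}\ge p^t/2$. Applying (P2) to the test function $n\one_{\{v\}}$ in each factor shows $\E w(v)^2\le2^t$. By the Cauchy-Schwarz inequality, $\E|U|\ge n/K$. Since $K\le4(2/p)^{2t}\le4\ell^{4c'}$, Lemma~\ref{lem:small} applies to some outcome if $c'$ is small.
\end{proof}

\subsection{Amplification}
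We say that \emph{seeds exist} if for every fixed $\varepsilon>0$ there are probes with some gain $g$, heights in $[g^{-1/2},\ell/g]$, cost $O(\log g)$ and a mass $p$ that satisfies $\log(2/p)\le\varepsilon(\log g)/D$. The constant in the cost may depend on $\varepsilon$.

\begin{lemma}\label{lem:amplify}
In Cases I and II, if seeds exist, then $\dep(G)=O(\log n)$.
\end{lemma}
\begin{proof}
In Case II choose $h$ such that $\tilde k=k/q^h$ lies in $[\ell,q\ell)$. In Case I let $h=0$ and $\tilde k=k$. Then $\ell\le\tilde k\le\ell^B$ for an integer constant $B$, and $h\le2D$. By~\eqref{eq:F} and Lemma~\ref{lem:ranges}, thinning $F_h$ by a factor $2$ gives a probe with one label, gain $1$, height $q^h$ and mean $1/2$ at every vertex. To \emph{advance} a probe with heights at least $1$, we multiply it by this probe, thin and spread. This divides the heights by $\tilde k$ and the mass by a constant, and adds at most $2D$ to the cost.

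Put $\delta=1/(4B)$. Choose $\theta>0$ small in terms of $B$, and then $\varepsilon$ small in terms of $B$, $\theta$ and $c'$. Take a seed for $\varepsilon$, and note that $\log g\ge D/\varepsilon$. If the labels of height less than $1$ carry half of the mass, we apply Lemma~\ref{lem:finish} to them with $z=\sqrt g$. Otherwise we discard them and proceed in rounds.

\emph{A round.} We are given a probe with cost $s$, gain $g$, mass $p$ and heights in $[1,\ell/g]$. Keeping half of the mass, we restrict either to the labels of height at least $\ell^{1-\delta}$ or to the others. We call the round \emph{high} or \emph{low} accordingly. Let $Z\le\ell$ be $g$ times the largest remaining height.

Call a sequence of labels $\sigma_1,\dots,\sigma_j$ \emph{complete} if $\prod_i(g^{1-\theta}y_{\sigma_i})\ge\tilde k$ and no proper prefix has this property. Then $j\ge2$ and $g^{(1-\theta)(j-1)}<\tilde k$, so $g^j\le\ell^{3B}$. Let $a(v)=\sum_\sigma\E w_\sigma(v)$, and let $a_j(v)$ be the sum of $\prod_i\E w_{\sigma_i}(v)$ over all complete sequences of length $j$. Every infinite sequence has exactly one complete prefix. Hence $\sum_ja_j(v)/a(v)^j=1$ whenever $a(v)>0$. The vertices with $a(v)\ge p/4$ contribute at least $p/4$ to $\|a\|_1$, and they satisfy $a(v)\le\sum_ja_j(v)(4/p)^{j-1}$. Therefore $\sum_{j\ge2}\|a_j\|_1(4/p)^j\ge1$, and we can fix $j$ with $\|a_j\|_1\ge(p/8)^j$.

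Take the product of $j$ copies, restrict it to complete sequences, and thin it. The result has gain $H=g^j$. Each of its heights has the form $\tilde ky$ with
\begin{equation}\label{eq:window}
H^{\theta}\le Hy\le ZH^\theta .
\end{equation}
Split the labels into those with $y<1$, those with $1\le y\le\ell/H$, and the rest. Keep a class that carries a third of the mass.

If it is the first class, the round is the \emph{last} one. Cover $[H^{\theta-1},1]$ by $6B$ subintervals whose endpoints have ratio at most $\sqrt\ell$, keep the heaviest one, and advance. By Lemma~\ref{lem:spread}, every new height times the new gain is at least $\min\{H^\theta,\sqrt\ell\}=H^\theta$.

Otherwise let $Y$ be the largest remaining $y$, and advance. The new gain is $g'=\min\{H,\ell/Y\}$ and the new heights lie in $[1,\ell/g']$, so another round can start. Write $g'=H^{1-d}$ and call $d$ the \emph{deficit} of the round. By~\eqref{eq:window} we have $0\le d\le\theta$. Thus $\log g$ grows by a factor of at least $3/2$ per round. Since $g\le\ell$, a last round occurs.

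\emph{The deficits sum to at most $1/2$.} First consider the rounds before the first low one. In a high round $\ell^{(1-\delta)(j-1)}<\tilde k$, so $j-1\le2B$. Also $HY\le\ell^j/\tilde k$. If the deficit is positive, then
\[
1<H/g'\le\Delta:=\ell^{j-1}/\tilde k<\sqrt\ell .
\]
These inequalities determine $j$, which we call $j^*$, and hence $\Delta$. Let $g_1$ be the gain after the first such round. All heights then exceed $\ell/H\ge\ell g_1^{-1-2\theta}$. So any $j^*-1$ labels satisfy $\prod_i(g_1^{1-\theta}y_{\sigma_i})\ge\tilde k\Delta g_1^{-6B\theta}$. If $\Delta\ge g_1^{6B\theta}$, the next round has $j<j^*$ and thus $Hy\le\Delta$ for all labels. It has no deficit, and any round directly after it is low. If $\Delta<g_1^{6B\theta}$, each later high round has deficit at most $\log\Delta/\log H$, and these sum to at most $9B\theta$.

Now consider the first low round. If it starts with $g\ge\ell^{\delta/2}$, then at most $1+\log_{3/2}(8B)$ rounds remain. Otherwise it has $Z\le\ell^{1-\delta/2}$. As long as no deficit occurs, the successive values of $H$ are at least squared, so their product is at most $\ell^{6B}$. By~\eqref{eq:window} and induction, $Hy\le\ell^{1-\delta/2+6B\theta}\le\ell$ in all remaining rounds, and no deficit occurs. For small $\theta$ the claim follows.

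\emph{Cost and mass.} A round replaces $s$ by at most $j(s+D)$ and $\log(2/p)$ by at most $j(\log(2/p)+C)$, where $C$ depends only on $B$. It multiplies $\log g$ by $j(1-d)$. The product of all factors $1-d$ is at least $1/2$, and the sum of $1/\log g$ over all rounds is at most $3\varepsilon/D$. So the probe produced by the last round has cost $O(\log H)$ and satisfies $\log(2/p)\le(4+6C)\varepsilon(\log H)/D$. For small $\varepsilon$, Lemma~\ref{lem:finish} applies with $z=H^\theta$.
\end{proof}

We obtain seeds in two ways. The first is immediate from Lemma~\ref{lem:spread}.

\begin{fact}\label{fact:seed}
Suppose a probe has gain $H\le\ell^2$ and all heights equal to $kY$, where $H^{-1/2}\le Y\le\ell H^{-1/2}$. Spreading it gives a gain $g\in[\sqrt H,H]$ and a height in $[g^{-1/2},\ell/g]$.
\end{fact}

\begin{lemma}\label{lem:pairwise}
In Case I, seeds exist if the following holds for some constant $K$ and every constant $M$. There is a random $S$-definable function $f\ge0$ with $|S|\le K$, such that $\E f(v)\le1$ for all $v$, $\E f(u)f(v)\le K$ for $u\ne v$, and the values in $[M,K\ell]$ contribute at least $1/K$ to $\E\|f\|_1$.
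\end{lemma}
\begin{proof}
Take independent copies $f_1,\dots,f_M$, with $M\ge K$. For each $i$ and each possible value $y\in[M,K\ell]$, let $w_{i,y}=(y/M)\one[f_i=y]$, with height $y/M$. The variables $X_i=\sum_y\ip{w_{i,y}}{\varphi_{i,y}}$ are independent. They satisfy $\E X_i\le\|\varphi\|_1/M$ and
\[
\E X_i^2\le K\|\varphi\|_1^2/M^2+\|\Phi\|^2/(Mn),
\]
where the two terms bound the off-diagonal and the diagonal part. Thinning by a factor $2$ gives a probe with gain $g=M/K$, heights in $[1,\ell/g]$, mass at least $1/(2K)$ and constant cost. Now choose $M$ large.
\end{proof}

\subsection{Graphs without long lines}
We begin with the case in which the neighborhood of a random vertex is almost pairwise independent.

\begin{lemma}\label{lem:caseII}
In Case II we have $\dep(G)=O(\log n)$ along a subsequence.
\end{lemma}
\begin{proof}
For a constant $M$, a number $j\le2D$ and random vertices $x_{i,a}$, let
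\[
f=\prod_{i=1}^j\frac qM\sum_{a=1}^M\one_{N(x_{i,a})}.
\]
Then $\E f(v)=1$ and $\E f(v)^2\le(q/M+1)^j$. By Lemma~\ref{lem:ranges}, $\E f(u)f(v)\le1+n^{-1/6}$ for $u\ne v$. Expanding the product writes $f$ as a sum of $H=M^j$ functions $w_\sigma$, each distributed as $F_j/H$.

Suppose $D=o(\log\ell)$. Let $j$ be least with $(q/\sqrt M)^j\ge k$. Then $j\sim D$ and $H=\ell^{o(1)}$. Thinning $(w_\sigma)$ by a factor $2$ gives a probe with gain $H$, height $(q/M)^j$, mass $1/2$ and cost $Mj$. Fact~\ref{fact:seed} applies. Since $M$ can be any large constant, seeds exist, and Lemma~\ref{lem:amplify} gives the claim.

Otherwise we may assume $\log\ell=O(D)$. Let $j$ be least with $\ell^j\ge2^Dn$. Equivalent vertices have the same individualized neighbors, so $\E[f(u)\one[u\equiv v]]\le(q\nu/n)^j=\ell^{-j}$ for $u\ne v$. Fix $u\ne v$, and let $X$ be the average of $f(u')\one[u'\text{ is a singleton}]$ over all $u'\in N(u)\setminus N(v)$. Then $\E X\ge1-2^{-D}$ and
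\[
\E X^2\le1+n^{-1/6}+\frac2k\Big(\frac{4\ell}M\Big)^j\le1+n^{-1/6}+2q\ell\,(8/M)^D\le1+2^{1-D}
\]
for large $M$. If $X>0$, then $u\not\equiv v$. So $O(D)$ random vertices separate $u$ from $v$ with probability at least $1-2^{2-D}$. Repeat this $O(\log n/D)$ times and take a union bound over all pairs.
\end{proof}

We turn to Case I with $\alpha\to\infty$, where neighborhoods cluster. By Lemma~\ref{lem:ranges} and $r^2\le\lambda r+k$,
\begin{equation}\label{eq:cluster}
\alpha^2=O(q),\qquad q=O(\ell^2),\qquad k=O(\ell^4),\qquad m\le r\le\lambda+\sqrt k=O(k/\sqrt q).
\end{equation}
Put $Z_j=\|F_j\|_1$. The matrix given by~\eqref{eq:F} is a linear combination of $I$, $A$ and $J$. Its eigenvalues show that
\begin{equation}\label{eq:Z}
\E Z_j^2\le2^j+\frac{\alpha^j}q+\frac{q^j}n,\qquad
\E\ip{F_j}{\varphi}^2\le\frac{\alpha^jr+q^j}n\|\varphi\|^2\quad\text{if }\ip\varphi1=0 .
\end{equation}
We write $\E[X;\mathcal A]$ for the expectation of $X$ times the indicator of the event $\mathcal A$.

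\begin{lemma}\label{lem:chain}
In Case I, suppose the graphs do not have long lines and $\alpha\to\infty$. Let $h\in\{2,3,4\}$ and $\tau=n/q^h$. Seeds exist if
\[
\tau=\Omega(1),\qquad\tau=o(q),\qquad r=O(\ell^h),\qquad\alpha^{h-1}=O(q),
\]
and $\E[Z_h;Z_h\le C_0]\ge3/4$ for some constant $C_0$.
\end{lemma}
\begin{proof}
Let $M$ be a large constant with $\tau\ge M^{-1/100}$. The implied constants below do not depend on $M$.

\emph{One step.} For $F=F_{h-1}$ put $\chi=\one[PF\le C_0]$, and define the random operator $Tf=F\cdot P(\chi f)$. It preserves definability at a cost of $h-1$ vertices. Its adjoint is $T^*\varphi=\chi\cdot P(F\varphi)$. For a random vertex $x$, the value $T^*\varphi(x)$ is distributed as $\one[Z_h\le C_0]\ip{F_h}\varphi$. For $\varphi\ge0$ we also have $\|T^*\varphi\|_1\le\ip{F}\varphi$. Split $\varphi$ into its mean and a function of mean zero. Then~\eqref{eq:Z} and the hypotheses give
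\[
\E\|T^*\varphi\|_1^2=O\Big(\|\varphi\|_1^2+\frac{\|\varphi\|^2}{\alpha\tau}\Big),\qquad
\E\|T^*\varphi\|^2=O\Big(\|\varphi\|_1^2+\frac{\|\varphi\|^2}{\tau}\Big).
\]
Moreover $0\le\E T^*\varphi\le P\varphi$, and $\|P\varphi\|^2\le\|\varphi\|_1^2+O(\|\varphi\|^2/q)$ by~\eqref{eq:cluster}. Let $M'\in\{1,M\}$. Averaging $M'$ independent copies of $T$ divides variances by $M'$, and $M'\tau\le q$. So the average satisfies both displayed estimates with $\tau$ replaced by $N=\max\{M'\tau,1\}$.

\emph{Iteration.} Let $f_0=n\one_{\{x_0\}}$ for a random vertex $x_0$, so that $\E\ip{f_0}\varphi^2=\|\varphi\|^2$. Obtain $f_i$ from $f_{i-1}$ by applying a fresh average of $M'$ copies of $T$. By induction there is a constant $C$ with
\begin{equation}\label{eq:chain}
\E\ip{f_i}\varphi^2\le C^i\big(\|\varphi\|_1^2+\|\varphi\|^2/N^i\big)\qquad\text{for }\varphi\ge0,\text{ as long as }N^{i-1}\le\alpha .
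\end{equation}
From now on let $M'=M$ and $N=M\tau$, and let $i$ be least with $N^i\ge\alpha$. Expanding the averages writes $f_i$ as a sum of $H=M^i$ definable functions $w_\sigma$, at cost $O(Mi)$. Their non-zero values are at least $n/N^i$, which we take as their height. Each $Hw_\sigma$ is distributed as the function $f_i$ for $M'=1$. So the two instances of~\eqref{eq:chain} give (P2), and (P3) with gain $H$, up to a factor $C^i$. Condition (P1) holds because $\E T\le P$ entrywise.

To bound the mass, write the entry of $\E T$ at an edge $(u,v)$ as $\pi(u,v)/k$. The numbers $\pi(u,v)=\E F(u)\chi(v)$ lie in $[0,1]$, and their average over all directed edges is $\E[Z_h;Z_h\le C_0]\ge3/4$. Let $Q$ be the entrywise minimum of $\E T$ and its transpose. Then $\ip1{Q1}\ge1/2$. The Blakley-Roy inequality~\cite{BR} states that $\ip1{Q^i1}\ge\ip1{Q1}^i$ for a symmetric non-negative matrix $Q$. So the mass is at least $2^{-i}$.

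\emph{Adjusting the height.} The height is $kY$ with $Y=q/N^i\le\ell$. If $i=1$ then $Y\to\infty$, and if $i\ge2$ then $N^i<\alpha^2=O(q)$. So $Y\ge H^{-1/2}$ for large $M$. Also $N^i\ge H^{0.99}$, and $N^{i-1}<\alpha$ gives $H\le\alpha^{1.1}$. If $Y\le\ell H^{-1/2}$, we thin and apply Fact~\ref{fact:seed}.

Otherwise $Y\ge\ell^{0.44}$. Let $j$ be least with $Y^j\ge kH^{-1/2}$. Since $k=\Omega(\alpha\ell)$ and $k=O(\ell^4)$, we have $2\le j\le10$. Consider the product of $j$ independent copies of $(Pw_\sigma)$, which has height $Y^j$. For a single copy, \eqref{eq:chain} bounds the left sides of (P2) and (P3) by $C^i\varphi^\top X\varphi/n^2$. Here
\[
X=cJ+(Y/k)A^2,
\]
with $c=1$ for (P2) and $c=1/H$ for (P3). This quadratic form is a sum of squares of linear forms with non-negative coefficients. So we can apply the bound to one factor after another, and obtain $C^{ij}\varphi^\top X^{\circ j}\varphi/n^2$ for the product.

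The entries of $X$ are at most $2Y$ on the diagonal, at most $2$ on edges and at most $c+2/N^i$ elsewhere. As $j\ge2$, it follows that $X^{\circ j}=O(cJ+A+Y^jI)$ entrywise. Furthermore $\varphi^\top A\varphi/n^2\le\|\varphi\|_1^2/q+r\|\varphi\|^2/n$. By~\eqref{eq:cluster} we have $q\ge H$ and $r=O(Y^j)$. So the product satisfies (P2), and (P3) with gain $H$, up to a factor $O(C^{10i})$. Again we thin and apply Fact~\ref{fact:seed}.

In both cases the mass is $2^{-O(i)}$, the cost is $O(Mi)$ and the gain is at least $M^{i/2}$. Since $M$ can be arbitrarily large, seeds exist.
\end{proof}

\begin{lemma}\label{lem:caseI}
In Case I, if the graphs do not have long lines, then seeds exist along a subsequence.
\end{lemma}
\begin{proof}
If $\alpha=O(1)$, apply Lemma~\ref{lem:pairwise} to $F_1$. So let $\alpha\to\infty$. By~\eqref{eq:cluster} we have $r=O(\ell^3)$. The last hypothesis of Lemma~\ref{lem:chain} holds whenever $\E Z_h^2=O(1)$, since $\E Z_h=1$. We use the first of the following options that holds along a subsequence.
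\begin{enumerate}
\item Suppose $\mu=O(\alpha)$, and take $h=2$. Then $\tau\sim\mu=o(q)$ and $\lambda\sim\alpha\mu=O(\ell^2)$, so $r=O(\ell^2)$. By~\eqref{eq:Z}, $\E Z_2^2=O(1)$. Lemma~\ref{lem:chain} applies.
\item Suppose $n=\Omega(q^4)$, and take $h=4$. Then $\tau=k/q^3=O(q/\alpha^4)$. So $\tau=o(q)$ and $\alpha^4=O(q)$, and $\E Z_4^2=O(1)$. Lemma~\ref{lem:chain} applies.
\item Suppose $\E[Z_3;Z_3\le C_0]\ge3/4$ for a constant $C_0$, and take $h=3$. We have $\tau=o(q)$ because $n=o(q^4)$. Non-zero values of $Z_3$ are at least $1/\tau$, so $\tau\ge1/C_0$. Lemma~\ref{lem:chain} applies.
\end{enumerate}
If none of them holds, then $\mu\ge\alpha$ and $\E[Z_3;Z_3>M]>1/4$ for every constant $M$. We apply Lemma~\ref{lem:pairwise} to $f=PF_2$, whose value at a random vertex is distributed as $Z_3$. By~\eqref{eq:Z}, $\E Z_3^2=O(\alpha^3/q+q/\mu+1)=O(\ell)$. So for a large constant $K$, the values in $[M,K\ell]$ contribute at least $1/8$.

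For $u\ne v$ we have $(A^3)_{uv}\le k+\lambda^2+\mu k=O(k\mu)$, since $\lambda^2\sim k\mu\alpha/\ell$. This entry counts the adjacent pairs in $N(u)\times N(v)$. By~\eqref{eq:F},
\[
\E f(u)f(v)\le4+\frac{\alpha^2(A^3)_{uv}}{k^2}+\frac{q^2\lambda}{k^2}=O\Big(1+\frac{\alpha^2}q+\frac\alpha\mu\Big)=O(1).\qedhere
\]
\end{proof}

\subsection{Graphs with long lines}\label{sec:lines}
The graphs of Fact~\ref{fact:lines} have a system of cliques of a common size $R$, called \emph{lines}. Every edge lies on exactly one line, and every vertex on $m$ lines. In the \emph{Steiner} case any two lines meet. In the \emph{Latin} case the lines form $m$ classes of $R$ disjoint lines, and lines from different classes meet. A vertex outside a line has $m$ or $m-1$ neighbors on it, respectively. For $m=2$ the graph is exceptional, so $m\ge3$. We have $R\ge\sqrt n$ and $R-2\le\lambda\le R+\mu$. With $\lambda>3m\mu$ this gives $\lambda\le2R$, $R\ge m^3$ and $\ell=\Theta(m)$.

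A line becomes definable when two of its vertices are individualized. Indeed, in the graph induced on their common neighbors, the vertices of the line have degree at least $R-3>\mu$ and the others have degree less than $\mu$. We call this \emph{fixing} the line.

In the Latin case with $m=3$, Miller's doubling argument~\cite{Miller} applies to the graph. If two lines through a vertex are definable, then so are the vertex and its third line. Hence, after fixing two lines that meet, all classes contain equally many definable lines. Fix a further line of the first class that is not yet definable. Its intersections with the definable lines of the second class yield as many new definable lines of the third class. So their number doubles, and $\dep(G)=O(\log n)$. We exclude this case from now on.

\xparagraph{Cones.}
Our construction follows the iterated random cones and the second moment analysis of Babai and Wilmes~\cite{BW}. Color refinement on $G$ does not color lines, so we must check what it can see of them.

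In the Steiner case, let $\Omega$ be the set of all lines and $b=m-1$. An \emph{apex} is a uniformly random line. In the Latin case, let $\Omega$ consist of the lines of the last $b=m-2$ classes. Successive apexes are drawn uniformly from the first and the second class in turn. We fix every apex that we draw. Note that $b\ge2$ and $bR\le|\Omega|\le bR+1$.

An apex $X$ divides $\Omega\setminus\{X\}$ into \emph{groups} of size $b$, one for each vertex of $X$, consisting of the lines through that vertex. If $X\in\Omega$, it forms a group by itself. A given vertex lies on $X$ with probability at most $2/R$. Two given lines share a group with probability at most $1/R$.

Let $C_X$ be the projection that averages a function on $\Omega$ over each group, and let $\Pi$ be the projection onto the functions of mean zero. Write $\preceq$ for the positive semidefinite order. Then
\begin{equation}\label{eq:cone}
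0\preceq\Pi\,\E C_X\preceq\Pi/b .
\end{equation}
In the Steiner case this holds since the off-diagonal entries of $\E C_X$ are all equal and the diagonal entries exceed them by $1/b$. In the Latin case $\E C_X-I/b$ is a positive multiple of the adjacency matrix of a regular complete multipartite graph.

For $f\colon\Omega\to\mathbb R$, let $\hat f(u)$ be the sum of $f$ over the lines of $\Omega$ through $u$. Call $f$ \emph{visible} if $\hat f$ is definable. In the Latin case we require this only up to adding a function that is constant on each line of the next apex class.

\begin{lemma}\label{lem:visible}
Let $f,f'$ be visible and let $X$ be the next apex. Then $C_Xf$, read as a function on the vertices of $X$ and as zero elsewhere, is definable. The functions $C_Xf$ and $C_Xf\cdot C_Xf'$ on $\Omega$ are visible.
\end{lemma}
\begin{proof}
On $X$, the functions $\hat f$ and $b\,C_Xf$ differ by a constant, and any added function is constant there. This proves the first claim. Next let $h$ be a definable function supported on $X$, and let $f''$ have the value $h(u)$ on the group of $u$. On $X$, the function $\widehat{f''}$ equals $bh$ plus a constant. Outside $X$ it equals $Ah$ in the Steiner case. In the Latin case we add the value of $h$ at the intersection of $X$ with the line of the other apex class through the given vertex. The sum is $(b+1)h$ on $X$ and $Ah$ outside. So $f''$ is visible.
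\end{proof}

A \emph{$(\kappa,\Lambda,a)$-family} is a random family of visible functions $f_\sigma\ge0$ whose sum $f$ satisfies $\E f=1$ and $\E ff^\top\preceq aJ+\Lambda\Pi$, and for which
\[
\E\sum\nolimits_\sigma f_\sigma(L)\one[f_\sigma(L')>0]\le\kappa-1/R\qquad\text{for all }L\ne L' .
\]
Fix a random line $L\in\Omega$ and apply $C_X$ to $|\Omega|\one_{\{L\}}$. By~\eqref{eq:cone}, this single function is a $(2/R,|\Omega|/b,1)$-family. We call it the \emph{initial} family. We use three operations.
\begin{description}
\item[Cone.] Applying $C_X$ to all functions gives a $(b\kappa,\Lambda/b,a)$-family.
\item[Double cone.] For two independent apexes $X,X'$ of the same class, the functions $C_Xf_\sigma/2$ and $C_{X'}f_\sigma/2$ form a $(b\kappa,3\Lambda/(4b),a)$-family.
\item[Square.] For an independent copy $(f'_\rho)$, the functions $C_Xf_\sigma\cdot C_Xf'_\rho$ form a family with parameters $\big(2(b\kappa)^2,\,6(\Lambda/b)^2,\,a^2+O(\Lambda^2/R)\big)$, provided that $\Lambda\ge b$, $a\le2$ and $(b\kappa)^2\ge2/R$.
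\end{description}
For the first parameter, take a union bound over the group of $L'$. The event that $L$ and $L'$ share a group contributes at most $1/R$. For the other parameters use~\eqref{eq:cone}. In a double cone, $\Lambda$ is multiplied by at most $1/(2b)+1/(2b^2)$. In a square, for given $X$, the Schur product theorem bounds the second moment matrix by
\[
(aJ+\Lambda C_X)^{\circ2}=a^2J+2a\Lambda C_X+\Lambda^2C_X\circ C_X .
\]
The claim follows from $\E[C_X\circ C_X]\preceq\E C_X/b+I/|\Omega|$ and $|\Omega|\ge b^2$.

\begin{lemma}\label{lem:linesI}
In Case I, if the graphs have long lines, then seeds exist along a subsequence.
\end{lemma}
\begin{proof}
Apply some cones to the initial family. The resulting function has non-zero values at least $\Lambda$, and $\kappa=O(1/\Lambda)$. Put $W=\Lambda/(mb)$. Initially $W>b$, and each cone divides $W$ by $b$. Since $b=n^{\Omega(1)}$, we reach $1<W\le b$ after $O(1)$ cones. If this $W$ is bounded, we use one cone fewer. So we may assume $W\to\infty$ and $W=O(m)$.

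Draw another apex $X$, and let $h$ be the definable function on $X$ from Lemma~\ref{lem:visible}. Let $U$ be the set of vertices $u\notin X$ with $Ah(u)>0$. For given $X$, the function $h$ is positive at a given vertex with probability at most $b/\Lambda$, and at two given vertices with probability $O(b^2/\Lambda^2)$. So $\Pr[u\in U]\le1/W$. Two distinct vertices have on average at most $2\lambda/R\le4$ common neighbors on $X$. Therefore
\[
\Pr[u,v\in U]=O(m^2b^2/\Lambda^2+b/\Lambda)=O(1/W^2).
\]
For $u\notin X$, the average of $h$ over $N(u)\cap X$ is an average over at least $(m-1)b$ lines. It has mean $1$ and second moment at most $1+2W$. So $\Pr[u\in U]=\Omega(1/W)$, and Lemma~\ref{lem:pairwise} applies to $W\one_U$.
\end{proof}

\begin{lemma}\label{lem:caseIII}
In Case III we have $\dep(G)=O(\log n)$.
\end{lemma}
\begin{proof}
Here $m=n^{o(1)}$. Put $g=1/(\kappa\Lambda)$. For the initial family $g=\Theta(1)$. Apply double cones as long as $\Lambda\ge2b^3$. This takes $\Theta(D)$ steps and ends with $b^2\le\Lambda<2b^3$ and $g=2^{\Theta(D)}$.

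While $g<m^{10}$, apply a square and then $O(1)$ cones that return $\Lambda$ to this range. Each iteration replaces $g$ by $g^2/12$ and doubles the number of individualized vertices, up to an additive constant. This number therefore stays $O(\log g)$. There are at most $\log\log n+O(1)$ iterations, so $a\le1+n^{-1/3}$ throughout. Also $\kappa\ge m^{-14}$ whenever we square. So the conditions of the operation hold. Finally, apply $O(\log g)$ cones until $\Lambda\le g^{-1/2}$. Then $\kappa\le bg^{-1/2}$, and $m^{10}\le g\le n^{O(1)}$ with $g\to\infty$.

Let $u\ne v$ be vertices, and choose $L\in\Omega$ that contains $u$ but not $v$. Draw an apex $X$. Except with probability $O(m/R)$, it avoids $u$, $v$ and the at most $m$ neighbors of $v$ on $L$. Then $X$ meets $L$ in a vertex $u'\in N(u)\setminus N(v)$. Condition on such an $X$. Let $h_\sigma$ be the definable function on $X$ given by $C_Xf_\sigma$. Let $Z$ be the sum of $h_\sigma(u')$ over all $\sigma$ for which $h_\sigma$ vanishes on $N(v)$. If $Z>0$, then some $Ah_\sigma$ separates $u$ from $v$.

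We have $\E Z\ge1-mb\kappa\ge1-g^{-1/5}$ and $\E Z^2\le a+\Lambda$. Hence $O(\log g)$ individualizations separate $u$ from $v$ with probability $1-g^{-\Omega(1)}$. Repeat this $O(\log n/\log g)$ times and take a union bound.
\end{proof}

\subsection{Correctness}
It remains to check that the constructions cover all graphs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, there is a sequence as in the standing assumptions. We may assume that all or none of its members have long lines. The Latin case with long lines and $m=3$ was settled directly. Otherwise, in Case I, Lemma~\ref{lem:caseI} or Lemma~\ref{lem:linesI} provides seeds, and Lemma~\ref{lem:amplify} applies. Case II is Lemma~\ref{lem:caseII}, and Case III is Lemma~\ref{lem:caseIII}. In every case $\dep(G)=O(\log n)$ along a subsequence. This contradicts $\dep(G)/\log n\to\infty$.
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclusion}
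A strongly regular graph either belongs to one of the exceptional families and needs $\Omega(\sqrt n)$ individualizations, or needs only $O(\log n)$. Plain color refinement is enough for this, and the exponential lower bounds for IR-algorithms on general graphs have no counterpart among the non-exceptional strongly regular graphs.

The cell selector of Lemma~\ref{lem:selector} looks ahead by exhaustive search. It would be valuable to know whether a practical rule, such as choosing a largest cell, also produces a leaf on a logarithmic level. We also do not know whether some selector makes all branches short.

Probes are not tied to strong regularity: Lemmas~\ref{lem:product} and~\ref{lem:spread} use only regularity and a bound on the number of common neighbors. A natural next target is the class of primitive coherent configurations of higher rank~\cite{SW}, where further exceptions have to be taken into account~\cite{Eberhard}.

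\end{document}
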